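\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Sharp Lieb--Thirring inequalities for radial potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lieb--Thirring (LT) inequality holds with the semi-classical constant for every radial potential if $d\ge5$ and $\gamma\ge1$. In these dimensions this extends a theorem of Carvalho Corso, Weidl and Zeng from shifted Coulomb potentials to all radial ones, and it settles the radial case of the LT conjecture for the sum of the eigenvalues. Rotational symmetry in five of the variables is enough, and an explicit Hardy term can be subtracted from the Laplacian. In dimensions $2$, $3$ and $4$ we obtain the semi-classical constant at the price of a repulsive inverse square term. For $0<\gamma<1$ we find the first two asymptotic terms of the optimal radial excess factor as $d\to\infty$, and we show that Coulomb potentials attain both.
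\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

Let $d\ge2$ and $\gamma>0$. We call a real potential $V\in L^1_{\rm loc}(\R^d)$ \emph{admissible} if $V_+\in L^{\gamma+d/2}(\R^d)$, where $t_\pm=\max\{\pm t,0\}$. For such $V$ the negative eigenvalues of $-\Delta-V$ satisfy the Lieb--Thirring inequality \cite{LT76}
\begin{equation}\label{eq:LT}
\Tr(-\Delta-V)_-^\gamma\le R\,L^\cl_{\gamma,d}\int_{\R^d}V_+^{\gamma+d/2}\dd x,
\qquad
L^\cl_{\gamma,d}\coloneqq\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)},
\end{equation}
with an excess factor $R$ that depends only on $\gamma$ and $d$. Weyl's law forces $R\ge1$.

Lieb and Thirring conjectured that one can take $R=1$ if $\gamma\ge1$ and $d\ge3$. Laptev and Weidl \cite{LW00} proved this for $\gamma\ge3/2$. The range $1\le\gamma<3/2$ is open. At $\gamma=1$ the best known factor is $R=2/\sqrt3$, due to Read and Schulz \cite{RS26}. The one-dimensional version of the conjecture was recently resolved in \cite{RS26,OAI26}.

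The bound with $R=1$ and $\gamma\ge1$ has been verified for certain operators with explicitly known spectrum. De la Bret\`eche \cite{dlB99} treated harmonic oscillators. Carvalho Corso, Weidl and Zeng \cite[Theorem 1.1]{CWZ24} treated the shifted Coulomb potentials
\begin{equation}\label{eq:Coulomb}
V(x)=\frac{\kappa}{|x|}-\Lambda,\qquad \kappa,\Lambda>0,
\end{equation}
for $d\ge3$ and $1\le\gamma<d/2$, the case $d=3$ being due to \cite[Section 5.2.2]{FLW23}. Frank, Helffer and Nicoleau have since determined the smallest exponent for which \eqref{eq:Coulomb} allows $R=1$. It is about $0.61$ for $d=2$, it is $2/3$ for $d=3$, and it is $1$ for $d\ge4$; see \cite{FHN26} and the companion work quoted there.

The range of exponents in \cite{CWZ24} is therefore optimal for $d\ge4$. Our aim is to enlarge the class of potentials, by an argument that needs no knowledge of the spectrum. We obtain the following.
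\begin{enumerate}[label=(\roman*)]
\item For $d\ge5$ and $\gamma\ge1$, inequality \eqref{eq:LT} holds with $R=1$ for \emph{all} radial potentials.
\item For potentials that are radial in $k\ge2$ of the variables, the same bound holds with an explicit inverse square correction. If $k\ge5$, the correction strengthens the inequality.
\item For $0<\gamma<1$, the optimal factor $R$ for radial potentials tends to $1$ as $d\to\infty$. We find the exact rate and its coefficient.
\end{enumerate}

\subsection{Main results (i)}
The first theorem assumes neither monotonicity nor smoothness of the potential.

\begin{theorem}[Optimal LT inequalities for radial potentials]\label{thm:radial}
Let $d\ge5$ and $\gamma\ge1$. Every admissible radial potential $V$ with $V_+\neq0$ satisfies
\[
\Tr(-\Delta-V)_-^\gamma<L^\cl_{\gamma,d}\int_{\R^d}V_+^{\gamma+d/2}\dd x .
\]
\end{theorem}

For $d\ge5$, the theorem of \cite{CWZ24} is the special case \eqref{eq:Coulomb}. The constant cannot be lowered, by Weyl's law. The condition $\gamma\ge1$ cannot be relaxed either, since Helffer and Robert \cite{HR90} showed that for each $\gamma<1$ the bound fails for some $V=E-|x|^2$.

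\subsection{Main results (ii)}
We derive Theorem~\ref{thm:radial} from a stronger estimate. For $2\le k\le d$ write $x=(y,z)\in\R^k\times\R^{d-k}$, and put
\[
c_2\coloneqq-\frac13,\quad c_3\coloneqq-\frac12,\quad c_4\coloneqq-\frac14,\quad c_5\coloneqq\frac1{60},\qquad
c_k\coloneqq\frac{k^2-7k+9}{12}\quad\text{for }k\ge6 .
\]
Note that $c_k>0$ for $k\ge5$, and that $c_k$ is always below the Hardy constant $(k-2)^2/4$. Operators containing $|y|^{-2}$ are defined by closing their quadratic form on $C_c^\infty(\{y\ne0\})$, which is a dense subspace of $H^1(\R^d)$.

\begin{theorem}[Improved estimate under partial symmetry]\label{thm:main}
Let $2\le k\le d$ and $\gamma\ge1$. If $V$ is admissible and depends only on $|y|$ and $z$, then
\begin{equation}\label{eq:main}
\Tr\Big(-\Delta-\frac{c_k}{|y|^2}-V\Big)_-^\gamma\le L^\cl_{\gamma,d}\int_{\R^d}V_+^{\gamma+d/2}\dd x .
\end{equation}
\end{theorem}

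In particular, the LT conjecture for $\gamma\ge1$ holds for every potential that is invariant under the rotations of five coordinates, however it depends on the others.

Theorem~\ref{thm:main} also gives new information on Coulomb potentials. Let $k=d\ge5$ and $\gamma=1$, and apply it to $\kappa|x|^{-1}-\Lambda-c_d|x|^{-2}$. As $\eta=\kappa/\sqrt\Lambda\to\infty$, the resulting bound for \eqref{eq:Coulomb} lies below the semi-classical value by an amount of order $\Lambda\eta^{d-2}$. The gain in \cite[Proposition 1.2]{CWZ24} is of order $\Lambda\eta^2$.

By duality, the Thomas--Fermi functional is a lower bound for the kinetic energy of fermions with a radial density if $d\ge5$.

\begin{corollary}[Kinetic energy inequality]\label{cor:kinetic}
Let $d\ge3$ and let $u_1,\dots,u_N\in H^1(\R^d)$ be orthonormal in $L^2(\R^d)$. Let $\bar\rho$ be the spherical average of $\rho=\sum_j|u_j|^2$. Then
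\[
\sum_{j=1}^N\int_{\R^d}|\nabla u_j|^2\dd x\ge
\frac{d}{d+2}\big(L^\cl_{0,d}\big)^{-2/d}\int_{\R^d}\bar\rho^{\,1+2/d}\dd x+c_d\int_{\R^d}\frac{\rho}{|x|^2}\dd x .
\]
\end{corollary}

For arbitrary densities, Nam \cite{Nam18} proved a bound with almost the Thomas--Fermi constant and a gradient error; see also \cite{SS23}. Ekholm and Frank \cite{EF06} showed that the full Hardy term can be subtracted in \eqref{eq:LT} if $R$ is enlarged. With $R=1$, our coefficient $c_d\sim d^2/12$ is optimal to leading order.

\begin{proposition}[Size of the correction]\label{prop:c}
Let $k=d\ge3$ and $0\le c<(d-2)^2/4$. If \eqref{eq:main} holds for $\gamma=1$ and all admissible radial $V$ with $c$ in place of $c_d$, then $c\le d(d-2)/12$.
\end{proposition}

\begin{remark}
We do not prove Theorem~\ref{thm:radial} for $d=3$ or $d=4$. There $c_d<0$, and Theorem~\ref{thm:main} implies neither the radial LT conjecture nor the Coulomb bounds of \cite{CWZ24,FHN26}.
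\end{remark}

\subsection{Main results (iii)}
Now let $0<\gamma<1$. Denote by $R^{\rm rad}_{\gamma,d}$ the optimal factor in \eqref{eq:LT} for radial potentials, and by $R^{\rm C}_{\gamma,d}\le R^{\rm rad}_{\gamma,d}$ the optimal factor for the family \eqref{eq:Coulomb}. With the Hurwitz zeta function $\zeta(s,\theta)$, set
\[
M_\gamma\coloneqq\max_{0<\theta\le1}\frac{\zeta(-\gamma,\theta)}{\Gamma(1+\gamma)}
=\max_{\theta\in\R}\,2\sum_{j=1}^\infty\frac{\sin(2\pi j\theta-\pi\gamma/2)}{(2\pi j)^{1+\gamma}} .
\]
The equality is Hurwitz's formula \cite[\S25.11]{DLMF}. The series is a nonzero continuous periodic function with mean zero, so $M_\gamma>0$.

\begin{theorem}[Optimal excess factor in high dimensions]\label{thm:small}
Let $0<\gamma<1$. As $d\to\infty$, both $R^{\rm rad}_{\gamma,d}$ and $R^{\rm C}_{\gamma,d}$ are of the form
\[
1+\big(C_\gamma+o(1)\big)\,d^{-\frac{1+\gamma}{1-\gamma}},
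\qquad
C_\gamma\coloneqq\frac{1-\gamma}{2}\,M_\gamma\,\big(12(1+\gamma)M_\gamma\big)^{\frac{1+\gamma}{1-\gamma}} .
\]
\end{theorem}

\begin{remark}
Since $\zeta(0,\theta)=\frac12-\theta$, the formal value of this expression at $\gamma=0$ is $1+\frac3{2d}+o(d^{-1})$. This agrees with the expansion of the optimal Cwikel--Lieb--Rozenblum factor for \eqref{eq:Coulomb} in \cite{CWZ24}.
\end{remark}

\subsection{Outline of the paper}
Section~\ref{sec:LT} contains the proofs of Theorems~\ref{thm:radial} and~\ref{thm:main}. The key observation is that the eigenvalue sum in an angular momentum channel is a convex function of the centrifugal coefficient. Together with an inequality of Buoso, Luzzini, Provenzano and Stubbe \cite{BLPS23} for the sphere, this allows us to replace the sum over channels by an integral. The additional integration raises the Riesz exponent to at least $3/2$, and after a change of variables the results of \cite{LW00} apply. The use of the logarithmic change of variables to count bound states of radial potentials by one-dimensional Riesz means is due to Glaser, Grosse and Martin \cite{GGM78}. For $k=2,3,5$ we need a one-parameter family of such transformations.

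Corollary~\ref{cor:kinetic} and Proposition~\ref{prop:c} are proved in Section~\ref{sec:Hardy}. Theorem~\ref{thm:small} is proved in Section~\ref{sec:small}, with a theorem of Hein\"avaara \cite{Hei23} taking the place of convexity. The appendices contain the elementary computations.

\section{On the sharp LT inequalities for radial potentials}\label{sec:LT}

\subsection{Separation of variables}\label{sec:sep}
Fix $2\le k\le d$, $\gamma>0$ and $c<(k-2)^2/4$, and let $H=-\Delta-c|y|^{-2}-V$. We use the notation
\[
r=|y|,\qquad \beta=\frac{k-1}2,\qquad n=d-k+1,\qquad \Omega=(0,\infty)\times\R^{d-k}\subset\R^n ,
\]
so that $\beta+n/2=d/2$. We regard $V$ as a function of $(r,z)\in\Omega$. If $k=d$, the variable $z$ is absent.

Let $T$ be a lower semi-bounded operator and $X$ a finite-dimensional subspace of a fixed form core. Denote by $T^X$ the Hermitian operator on $X$ given by the form of $T$. By the min-max principle, $\Tr(T^X)_-^\gamma$ increases with $X$ and
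\begin{equation}\label{eq:sup}
\Tr T_-^\gamma=\sup_X\Tr(T^X)_-^\gamma .
\end{equation}
Replacing $V$ by $V_+$ can only increase $\Tr H_-^\gamma$. Moreover, for $X\subset C_c^\infty(\{y\neq0\})$ the matrix $H^X$ depends continuously on $V\in L^{\gamma+d/2}(\R^d)$. To bound $\Tr H_-^\gamma$ by a multiple of $\int V_+^{\gamma+d/2}$, we may therefore assume that
\begin{equation}\label{eq:smooth}
0\le V\in C_c^\infty(\Omega).
\end{equation}

For $a\ge-1/4$ define
\[
T_a\coloneqq-\partial_r^2-\Delta_z+\frac{a}{r^2}-V\quad\text{in }L^2(\Omega,\mathrm dr\dd z),
\qquad
\Phi_\gamma(a)\coloneqq\Tr(T_a)_-^\gamma ,
\]
with form core $C_c^\infty(\Omega)$. Expanding in spherical harmonics on $\mathbb S^{k-1}$ gives
\begin{equation}\label{eq:channels}
\Tr H_-^\gamma=\sum_{\ell=0}^\infty m_\ell\,\Phi_\gamma(a_\ell),
\qquad a_\ell\coloneqq\nu_\ell^2-\frac14-c,\qquad \nu_\ell\coloneqq\ell+\frac{k-2}2 ,
\end{equation}
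where $m_0=1$ and
\begin{equation}\label{eq:mult}
m_\ell=\frac{(2\ell+k-2)\,(\ell+k-3)!}{(k-2)!\,\ell!}\qquad\text{for }\ell\ge1 .
\end{equation}

\subsection{Phase space bounds}
For $p>0$ put $[t]^p\coloneqq t_+^p/\Gamma(p+1)$. The beta integral reads
\begin{equation}\label{eq:beta}
\frac1{\Gamma(\alpha)}\int_0^\infty[t-a]^p\,a^{\alpha-1}\dd a=[t]^{p+\alpha},\qquad\alpha>0 .
\end{equation}
We also set
\[
\mathrm d\lambda\coloneqq(4\pi)^{-n/2}\dd r\dd z,\qquad
\omega\coloneqq\frac{|\mathbb S^{k-1}|}{(4\pi)^\beta}=\frac{\Gamma(\beta)}{(k-2)!},
\]
where the last equality is the duplication formula. Then
\begin{equation}\label{eq:classical}
L^\cl_{\gamma,d}\int_{\R^d}V_+^{\gamma+d/2}\dd x=\Gamma(\gamma+1)\,\omega\int_\Omega r^{2\beta}\,[V]^{\gamma+d/2}\dd\lambda .
\end{equation}

We use two results of Laptev and Weidl \cite{LW00}, both valid for exponents $\sigma\ge3/2$. First, \eqref{eq:LT} holds with $\gamma=\sigma$ and $R=1$ in every dimension. Second, if $B(t)\ge0$ is a measurable family of compact operators on a separable Hilbert space and the integral below is finite, then
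\begin{equation}\label{eq:LW}
\Tr\big(-\partial_t^2\otimes1-B\big)_-^\sigma\le L^\cl_{\sigma,1}\int_\R\Tr B(t)^{\sigma+1/2}\dd t .
\end{equation}

Below, $N(T)$ is the maximal dimension of a subspace of $C_c^\infty(\Omega)$ on which the quadratic form of $T$ is negative definite. The classical Liouville transformation turns \eqref{eq:LW} into a weighted bound.

\begin{lemma}\label{lem:weight}
Let $w=w(r)>0$ be smooth on $(0,\infty)$, and put
\[
q_w\coloneqq w^{1/4}\big(w^{-1/4}\big)''=\frac5{16}\Big(\frac{w'}w\Big)^2-\frac{w''}{4w}.
\]
Let $U$ be continuous on $\Omega$ with $U_+$ compactly supported, and let $\sigma\ge3/2$. Then
\[
\frac1{\Gamma(\sigma)}\int_0^\infty N\big(-\partial_r^2-\Delta_z+q_w-U+sw\big)\,s^{\sigma-1}\dd s
\le\int_\Omega w^{-\sigma}\,[U]^{\sigma+n/2}\dd\lambda .
\]
\end{lemma}

\begin{proof}
We may replace $U$ by $U_+$. Let $t=\int_1^r\sqrt w$, and write $u\in C_c^\infty(\Omega)$ as $u(r,z)=w(r)^{-1/4}\psi(t,z)$. An integration by parts gives
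\[
\int\big(|\partial_ru|^2+q_w|u|^2\big)\dd r=\int w^{-1/2}|\partial_r\psi|^2\dd r=\int|\partial_t\psi|^2\dd t .
\]
Also $|u|^2\dd r=w^{-1}|\psi|^2\dd t$. Hence the quadratic form in the statement equals
\[
\iint\Big(|\partial_t\psi|^2+w^{-1}\big(|\nabla_z\psi|^2-U|\psi|^2\big)+s|\psi|^2\Big)\dd t\dd z .
\]
Define $B(t)\coloneqq w(r)^{-1}\big(-\Delta_z-U(r,\cdot)\big)_-$ in $L^2(\R^{n-1})$; for $n=1$ this means $B=U/w$. Extend $B$ and $\psi$ by zero to all $t\in\R$. The form above is bounded from below by that of $-\partial_t^2\otimes1-B+s$. Thus the left side of the claimed inequality is at most $\Tr(-\partial_t^2\otimes1-B)_-^\sigma/\Gamma(\sigma+1)$.

The scalar Laptev--Weidl bound in $\R^{n-1}$ gives
\[
\Tr B(t)^{\sigma+1/2}\le w^{-\sigma-1/2}\,L^\cl_{\sigma+1/2,n-1}\int U(r,z)^{\sigma+n/2}\dd z ,
\]
which is a trivial identity for $n=1$. Insert this into \eqref{eq:LW}. The claim follows from $\mathrm dt=\sqrt w\dd r$ and $L^\cl_{\sigma,1}L^\cl_{\sigma+1/2,n-1}=L^\cl_{\sigma,n}$.
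\end{proof}

From this we deduce two bounds for averages of $\Phi_\gamma$. The second one involves the function
\[
\delta(v)\coloneqq\frac{v(6-5v)}4\ge0,\qquad 0\le v\le1 .
\]

\begin{lemma}\label{lem:average}
Assume \eqref{eq:smooth}. For $\alpha\ge3/2$ and $\gamma>0$,
\begin{equation}\label{eq:avA}
\frac1{\Gamma(\alpha)}\int_0^\infty\Phi_\gamma\big(a-\tfrac14\big)\,a^{\alpha-1}\dd a
\le\Gamma(\gamma+1)\int_\Omega r^{2\alpha}\,[V]^{\gamma+\alpha+n/2}\dd\lambda .
\end{equation}
For $\alpha\ge1/2$,
\begin{equation}\label{eq:avB}
\frac1{\Gamma(\alpha)}\int_0^\infty\Phi_1(a)\,a^{\alpha-1}\dd a
\le\int_\Omega r^{2\alpha}\int_0^1\alpha v^{\alpha-1}\Big[V-\frac{\delta(v)}{r^2}\Big]^{1+\alpha+n/2}\dd v\dd\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Both bounds start from $\Phi_\gamma(a)=\gamma\int_0^\infty N(T_a+E)\,E^{\gamma-1}\dd E$. All integrands are non-negative, so the order of integration may be changed freely.

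For $w=r^{-2}$ we have $q_w=-1/(4r^2)$. Lemma~\ref{lem:weight} with $U=V-E$ and $\sigma=\alpha$ gives
\[
\frac1{\Gamma(\alpha)}\int_0^\infty N(T_{a-1/4}+E)\,a^{\alpha-1}\dd a\le\int_\Omega r^{2\alpha}\,[V-E]^{\alpha+n/2}\dd\lambda .
\]
Integrating against $\gamma E^{\gamma-1}\dd E$ and using \eqref{eq:beta}, we obtain \eqref{eq:avA}.

For \eqref{eq:avB} we decompose the quadrant $a,E>0$ into the rays $E=\tau a$. With $w_\tau\coloneqq r^{-2}+\tau$ this gives
\begin{equation}\label{eq:rays}
\int_0^\infty\Phi_1(a)\,a^{\alpha-1}\dd a=\int_0^\infty\!\!\int_0^\infty N(T_0+aw_\tau)\,a^{\alpha}\dd a\dd\tau .
\end{equation}
Put $v=(1+\tau r^2)^{-1}$. Then $w_\tau^{-1}=r^2v$, $w_\tau'/w_\tau=-2v/r$ and $w_\tau''/w_\tau=6v/r^2$. Hence $q_{w_\tau}=-\delta(v)/r^2$. We apply Lemma~\ref{lem:weight} to the inner integral in \eqref{eq:rays}, with $\sigma=\alpha+1\ge3/2$ and $U=V+q_{w_\tau}\le V$. The left side of \eqref{eq:avB} is then at most
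\[
\alpha\int_\Omega\int_0^\infty(r^2v)^{\alpha+1}\Big[V-\frac{\delta(v)}{r^2}\Big]^{1+\alpha+n/2}\dd\tau\dd\lambda .
\]
At fixed $r$, the substitution $|\mathrm d\tau|=r^{-2}v^{-2}\dd v$ yields \eqref{eq:avB}.
\end{proof}

\subsection{From sums to integrals}
The next lemma reduces the comparison of \eqref{eq:channels} with an integral to a scalar inequality that does not involve $V$.

\begin{lemma}\label{lem:transfer}
Assume \eqref{eq:smooth}. Let $\gamma>0$, and let $\pi$ be a locally finite positive measure on $[-1/4,\infty)$ such that
\begin{equation}\label{eq:hyp}
\sum_{\ell=0}^\infty m_\ell\,(\xi-a_\ell)_+^\gamma\le\int(\xi-a)_+^\gamma\dd\pi(a)\qquad\text{for all }\xi\in\R .
\end{equation}
Then $\Tr H_-^\gamma\le\int\Phi_\gamma\dd\pi$.
\end{lemma}

\begin{proof}
Fix a finite-dimensional $X\subset C_c^\infty(\Omega)$. Then $T_a^X=aB-A$, where $A=-T_0^X$ and $B=(r^{-2})^X$ is positive definite. We claim that there is a locally finite positive measure $\varrho$ on $\R$ with
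\begin{equation}\label{eq:rep}
\Tr(A-aB)_+^\gamma=\int_\R(\xi-a)_+^\gamma\dd\varrho(\xi)\qquad\text{for all }a\in\R .
\end{equation}

For $\gamma=1$ the left side is the maximum of the affine functions $\Tr P(A-aB)$ over $0\le P\le1$. It is thus convex in $a$, and it vanishes for large $a$. So \eqref{eq:rep} holds with $\varrho$ equal to its second derivative. Only this case is needed for Theorems~\ref{thm:radial} and~\ref{thm:main}.

For general $\gamma$ we use the main theorem of \cite{Hei23}. It states that for Hermitian matrices $A,B$ there is a positive measure $\mu$ on $\R^2$ such that
\[
\Tr\tilde f(p_1A+p_2B)=\int_{\R^2}f(p_1s+p_2t)\dd\mu(s,t),\qquad
\tilde f(p)\coloneqq\int_0^1\frac{1-u}u\,f(pu)\dd u ,
\]
for all $p_1,p_2\in\R$ and all measurable $f$ for which $f(p)/p$ is locally integrable. We take $f(p)=p_+^\gamma$, so that $\tilde f=f/(\gamma(\gamma+1))$. For large $K$ we have $\pm A-KB\le0$, and therefore $|s|\le Kt$ for $\mu$-almost all $(s,t)$. The origin does not contribute to the integral, so
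\[
\Tr(A-aB)_+^\gamma=\gamma(\gamma+1)\int_{\{t>0\}}(s/t-a)_+^\gamma\;t^\gamma\dd\mu(s,t).
\]
Hence we can take for $\varrho$ the image of $\gamma(\gamma+1)t^\gamma\dd\mu$ under $(s,t)\mapsto s/t$. Its total mass is $\Tr B^\gamma<\infty$.

Integrating \eqref{eq:hyp} against $\varrho$ and using \eqref{eq:rep} and \eqref{eq:sup}, we find
\[
\sum_\ell m_\ell\Tr(T_{a_\ell}^X)_-^\gamma\le\int\Tr(T_a^X)_-^\gamma\dd\pi(a)\le\int\Phi_\gamma\dd\pi .
\]
Each term on the left increases with $X$, and finitely many subspaces are contained in their sum. By \eqref{eq:sup} and \eqref{eq:channels}, the supremum of the left side over $X$ is $\Tr H_-^\gamma$.
\end{proof}

To verify \eqref{eq:hyp} for $\gamma=1$ we use the bound
\begin{equation}\label{eq:sphere}
\sum_{\ell=0}^\infty m_\ell\,\big(\xi-\nu_\ell^2+b_k\big)_+\le\omega\,[\xi]^{\beta+1}\quad\text{for all }\xi\in\R,
\qquad b_k\coloneqq\frac{k^2-7k+9}{12}.
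\end{equation}
This is the shifted Berezin--Li--Yau inequality for $\mathbb S^{k-1}$ from \cite[Section 4.1]{BLPS23}, written in our notation. A short proof for all $k\ge2$ is given in Appendix~\ref{app:sphere}.

\subsection{Proving the optimal LT inequality for radial potentials}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take $c=c_k$ and assume \eqref{eq:smooth}. In Steps 1--3 we have $\gamma=1$.

\emph{Step 1: the cases $k=4$ and $k\ge6$.} On $[-1/4,\infty)$ consider the measure
\[
\mathrm d\pi_0(a)\coloneqq\frac{\omega}{\Gamma(\beta)}\Big(a+\frac14\Big)^{\beta-1}\dd a .
\]
For $k\ge4$ we have $\beta\ge3/2$. Thus \eqref{eq:avA} with $\alpha=\beta$ and \eqref{eq:classical} show that
\begin{equation}\label{eq:pi0}
\int\Phi_\gamma\dd\pi_0\le L^\cl_{\gamma,d}\int_{\R^d}V^{\gamma+d/2}\dd x\qquad\text{for every }\gamma>0 .
\end{equation}
In the present cases $c_k=b_k$, so $a_\ell=\nu_\ell^2-b_k-\frac14$. By \eqref{eq:sphere} and \eqref{eq:beta},
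\[
\sum_\ell m_\ell(\xi-a_\ell)_+\le\omega\big[\xi+\tfrac14\big]^{\beta+1}=\int(\xi-a)_+\dd\pi_0(a).
\]
Lemma~\ref{lem:transfer} and \eqref{eq:pi0} now give \eqref{eq:main}.

\emph{Step 2: the cases $k=2,3$.} Here $c_k=b_k-\frac14$, so $a_\ell=\nu_\ell^2-b_k$. By \eqref{eq:sphere} and \eqref{eq:beta}, condition \eqref{eq:hyp} holds for $\mathrm d\pi=\omega\,\Gamma(\beta)^{-1}a^{\beta-1}\dd a$ on $(0,\infty)$. We apply Lemma~\ref{lem:transfer} and then \eqref{eq:avB} with $\alpha=\beta\ge1/2$. Since $\delta\ge0$, we obtain
\[
\Tr H_-\le\omega\int_\Omega r^{2\beta}\,[V]^{1+d/2}\dd\lambda .
\]
By \eqref{eq:classical}, this is \eqref{eq:main}.

\emph{Step 3: the case $k=5$.} As $b_5=-1/12$, the method of Step 1 would give a correction of the wrong sign. We overcome this by keeping the term $\delta$ in \eqref{eq:avB}.

We have $\beta=2$ and $\omega=1/6$. In Appendix~\ref{app:five} we deduce from \eqref{eq:sphere} that
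\begin{equation}\label{eq:five}
\sum_\ell m_\ell(\xi-a_\ell)_+\le\frac1{36}\Big(\xi_+^3+\frac98\,\xi_+^2\Big)
=\frac16\int_0^\infty(\xi-a)_+\Big(a+\frac38\Big)\dd a .
\end{equation}
Let $p=1+d/2=3+n/2$. For fixed $(r,z)\in\Omega$ define the non-increasing function
\[
f(s)\coloneqq r^{-2}\,[V-sr^{-2}]^{p-1},\qquad\text{so that}\qquad [V-sr^{-2}]^p=[V]^p-\int_0^sf .
\]
Lemma~\ref{lem:transfer}, followed by \eqref{eq:avB} with $\alpha=2$ and with $\alpha=1$, gives
\begin{equation}\label{eq:fiveJ}
\Tr H_-\le\frac16\int_\Omega r^4\big([V]^p+J\big)\dd\lambda,
\end{equation}
where
\[
J\coloneqq\frac38\int_0^1f(\delta(v))\dd v-\int_0^12v\int_0^{\delta(v)}f(s)\dd s\dd v .
\]

We show that $J\le0$. The function $\delta$ is concave and non-negative on $[0,1]$, and its maximum is $\delta_*=\delta(3/5)=9/20$. Let $\bar f$ be the mean value of $f$ on $[0,\delta_*]$. By concavity, $\delta$ lies above the piecewise linear function $\chi$ with nodes $\chi(0)=\chi(1)=0$ and $\chi(3/5)=\delta_*$. Since $f$ is non-increasing,
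\[
\int_0^1f(\delta(v))\dd v\le\int_0^1f(\chi(v))\dd v=\bar f .
\]
Monotonicity of $f$ also gives $\int_0^sf\ge s\bar f$ for $0\le s\le\delta_*$. Therefore
\[
\int_0^12v\int_0^{\delta(v)}f(s)\dd s\dd v\ge\bar f\int_0^12v\,\delta(v)\dd v=\frac38\,\bar f .
\]
Thus $J\le0$, and \eqref{eq:main} follows from \eqref{eq:fiveJ} and \eqref{eq:classical}.

\emph{Step 4: the case $\gamma>1$.} We use the argument of Aizenman and Lieb \cite{AL78}. The case $\gamma=1$ is now known for all admissible potentials with the given symmetry, and so for $V-E$ with $E>0$. Hence
\begin{align*}
\Tr H_-^\gamma&=\gamma(\gamma-1)\int_0^\infty\Tr(H+E)_-\,E^{\gamma-2}\dd E\\
&\le\frac{\gamma(\gamma-1)}{(4\pi)^{d/2}}\int_{\R^d}\int_0^\infty[V-E]^{1+d/2}\,E^{\gamma-2}\dd E\dd x .
\end{align*}
By \eqref{eq:beta}, the last expression is the right side of \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radial}]
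Put $U=(V-c_d|x|^{-2})_+$. Since $c_d>0$, we have $U\le V_+$, with strict inequality wherever $V>0$. Moreover, $-\Delta-V\ge-\Delta-c_d|x|^{-2}-U$ in the sense of forms. Theorem~\ref{thm:main} with $k=d$ gives
\[
\Tr(-\Delta-V)_-^\gamma\le L^\cl_{\gamma,d}\int_{\R^d}U^{\gamma+d/2}\dd x<L^\cl_{\gamma,d}\int_{\R^d}V_+^{\gamma+d/2}\dd x .\qedhere
\]
\end{proof}

\section{On the kinetic energy and the inverse square term}\label{sec:Hardy}

\begin{proof}[Proof of Corollary~\ref{cor:kinetic}]
The radial potential $V=(\bar\rho/L^\cl_{0,d})^{2/d}$ belongs to $L^{1+d/2}(\R^d)$ by the Sobolev and Jensen inequalities. It satisfies $\int V\rho=\int V\bar\rho$. The variational principle and Theorem~\ref{thm:main} give
\[
\sum_j\int|\nabla u_j|^2\dd x-c_d\int\frac{\rho}{|x|^2}\dd x\ge\int V\bar\rho\dd x-L^\cl_{1,d}\int V^{1+d/2}\dd x .
\]
Since $L^\cl_{1,d}=\frac2{d+2}L^\cl_{0,d}$, the right side equals $\frac d{d+2}\int V\bar\rho\dd x$.
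\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:c}]
Let $H_0=-\Delta+|x|^2$. For $V=E-|x|^2$ with $E>0$, the assumed inequality reads
\[
\Tr\big(H_0-c|x|^{-2}-E\big)_-\le\frac{E^{d+1}}{2^d(d+1)!}.
\]
Integrating against $t^2e^{-tE}\dd E$, we get $\Tr e^{-t(H_0-c|x|^{-2})}\le(2t)^{-d}$ for all $t>0$.

By Mehler's formula, $\Tr e^{-tH_0}=(2\sinh t)^{-d}$, and the diagonal of the kernel of $e^{-tH_0}$ is proportional to $e^{-|x|^2\tanh t}$. The mean of $|x|^{-2}$ with respect to this Gaussian is $2\tanh t/(d-2)$. The Peierls--Bogoliubov inequality therefore yields
\[
(2\sinh t)^{-d}\exp\Big(\frac{2c\,t\tanh t}{d-2}\Big)\le(2t)^{-d}.
\]
Take logarithms, divide by $t^2$ and let $t\downarrow0$. This gives $2c/(d-2)\le d/6$.
\end{proof}

\section{On the optimal excess factor for exponents below one}\label{sec:small}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Throughout, $\gamma\in(0,1)$ is fixed, $d\ge14$, and $o(1)$ refers to $d\to\infty$.

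\emph{Step 1: multiplicities.} For $k\ge4$ put $e_i=i-\frac{k-2}2$, $1\le i\le k-3$. These numbers are symmetric about zero, so \eqref{eq:mult} can be written for all $\ell\ge0$ as
\[
m_\ell=\frac{2\nu_\ell}{(k-2)!}\prod_{i=1}^{k-3}(\nu_\ell+e_i)=\frac{2\nu_\ell^{k-2}}{(k-2)!}\prod_{e_i>0}\Big(1-\frac{e_i^2}{\nu_\ell^2}\Big).
\]
Every factor of the last product lies in $(0,1)$. Hence
\begin{equation}\label{eq:multbounds}
1-\frac{\sigma_k}{\nu_\ell^2}\le\frac{(k-2)!\,m_\ell}{2\nu_\ell^{k-2}}\le e^{-\sigma_k/\nu_\ell^2},
\qquad
\sigma_k\coloneqq\sum_{e_i>0}e_i^2=\frac{(k-2)(k-3)(k-4)}{24}.
\end{equation}

\emph{Step 2: Riemann sums.} For $h>0$ and $\theta\in(0,1]$ let $s_j=h(j+\theta)$, and define
\begin{equation}\label{eq:Sigma}
\Sigma_{h,\theta}[g]\coloneqq h\sum_{j=0}^\infty s_j^\gamma g(s_j),\qquad I[g]\coloneqq\int_0^\infty s^\gamma g(s)\dd s .
\end{equation}
For $1\le\alpha\le5$ let
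\[
g_\alpha(s)\coloneqq\Big(1-\frac sd\Big)^{d-\alpha}\Big(1-\frac s{2d}\Big)^\gamma\quad\text{for }0\le s\le d,
\qquad g_\alpha(s)\coloneqq0\quad\text{for }s>d .
\]
Given $\tau>0$, put $h=d/\tau$. The substitution $\nu=\tau(1-s/d)$ shows that
\begin{equation}\label{eq:subst}
\frac{\sum_\nu\nu^{d-\alpha}(\tau^2-\nu^2)^\gamma}{\int_0^\tau\nu^{d-\alpha}(\tau^2-\nu^2)^\gamma\dd\nu}
=\frac{\Sigma_{h,\theta}[g_\alpha]}{I[g_\alpha]},
\end{equation}
where the sum runs over $\nu\in(\tau-\theta+\mathbb Z)\cap(0,\tau)$.

The functions $g_\alpha$ are of class $C^2$. Since $(1-s/d)^{d-7}\le e^{-s/2}$ on $[0,d]$, they satisfy $|g_\alpha|+|g_\alpha'|+|g_\alpha''|\le Ke^{-s/2}$ with an absolute constant $K$. Lemma~\ref{lem:Riemann} below and dominated convergence give
\begin{equation}\label{eq:Riemann}
\big|\Sigma_{h,\theta}[g_\alpha]-I[g_\alpha]-\zeta(-\gamma,\theta)h^{1+\gamma}\big|\le Ch^2,
\qquad I[g_\alpha]=\Gamma(1+\gamma)+o(1),
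\end{equation}
with $C$ depending only on $\gamma$. Finally, differentiation shows that
\begin{equation}\label{eq:max}
\max_{h>0}\Big(M_\gamma h^{1+\gamma}-\frac d{24}h^2\Big)=C_\gamma\,d^{-\frac{1+\gamma}{1-\gamma}},
\quad\text{attained at}\quad
h_*\coloneqq\Big(\frac{12(1+\gamma)M_\gamma}d\Big)^{\frac1{1-\gamma}} .
\end{equation}
Multiplying the two coefficients by factors $1+o(1)$ changes this maximum by a factor $1+o(1)$.

\emph{Step 3: the upper bound for radial potentials.} Take $k=d$ and $c=0$ in Section~\ref{sec:LT}, and define
\[
S_d(\tau)\coloneqq\frac{\sum_\ell m_\ell\,(\tau^2-\nu_\ell^2)_+^\gamma}{\frac2{(d-2)!}\int_0^\tau\nu^{d-2}(\tau^2-\nu^2)^\gamma\dd\nu},
\qquad S_d^*\coloneqq\sup_{\tau>0}S_d(\tau).
\]
Given $\tau$, choose $\theta\in(0,1]$ with $\tau-\theta\in\nu_0+\mathbb Z$. Only terms with $\nu_\ell<\tau$ contribute to the sum. So \eqref{eq:multbounds}, \eqref{eq:subst} and \eqref{eq:Riemann} give
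\[
S_d(\tau)\le e^{-\sigma_dh^2/d^2}\,\frac{\Sigma_{h,\theta}[g_2]}{I[g_2]}
\le\exp\Big(\frac{\Gamma(1+\gamma)}{I[g_2]}M_\gamma h^{1+\gamma}-\Big(\frac{\sigma_d}{d^2}-\frac C{I[g_2]}\Big)h^2\Big).
\]
The two coefficients in the exponent do not depend on $\tau$. They equal $(1+o(1))M_\gamma$ and $(1+o(1))d/24$. By \eqref{eq:max},
\[
S_d^*\le1+\big(C_\gamma+o(1)\big)\,d^{-\frac{1+\gamma}{1-\gamma}} .
\]
Under the substitution $a=\nu^2-\frac14$, the measure $\pi_0$ becomes $\frac2{(d-2)!}\nu^{d-2}\dd\nu$. Thus \eqref{eq:hyp} holds with $\pi=S_d^*\pi_0$: for $\xi=\tau^2-\frac14$ this is the definition of $S_d^*$, and for $\xi\le-\frac14$ both sides vanish. Lemma~\ref{lem:transfer} and \eqref{eq:pi0} give $R^{\rm rad}_{\gamma,d}\le S_d^*$.

\emph{Step 4: the lower bound for Coulomb potentials.} Let $V=2\tau|x|^{-1}-1$. The eigenvalues of $-\Delta-V$ below $1$ are $1-\tau^2/\nu^2$ with $\nu=j+\frac{d-1}2$, $j\ge0$. Their multiplicities are the numbers $m_j$ for $k=d+1$; see \cite[Section 4.2.3]{FLW23}. Evaluating both sides by the beta integral (see also \cite[Section 2]{FHN26}), one finds
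\[
L^\cl_{\gamma,d}\int_{\R^d}V_+^{\gamma+d/2}\dd x=\frac2{(d-1)!}\int_0^\tau\nu^{d-1-2\gamma}(\tau^2-\nu^2)^\gamma\dd\nu .
\]
The lower bound in \eqref{eq:multbounds} gives
\[
\Tr(-\Delta-V)_-^\gamma\ge\frac2{(d-1)!}\sum_\nu\Big(1-\frac{\sigma_{d+1}}{\nu^2}\Big)\nu^{d-1-2\gamma}(\tau^2-\nu^2)^\gamma .
\]
Here we may sum over all $\nu\in(\frac{d-1}2+\mathbb Z)\cap(0,\tau)$. Indeed, the additional points satisfy $\nu^2\le(d-3)^2/4\le\sigma_{d+1}$, so their terms are not positive.

Let $\theta$ be a maximizer of $\zeta(-\gamma,\cdot)$ on $(0,1]$. Choose $\tau\in\frac{d-1}2+\theta+\mathbb Z$ with $|\tau-d/h_*|\le1$. Then $h=d/\tau=(1+o(1))h_*$, which tends to zero. The substitution of Step 2 and \eqref{eq:Riemann} give
\begin{align*}
R^{\rm C}_{\gamma,d}&\ge\frac{\Sigma_{h,\theta}[g_{1+2\gamma}]-\sigma_{d+1}\tau^{-2}\,\Sigma_{h,\theta}[g_{3+2\gamma}]}{I[g_{1+2\gamma}]}\\
&=1+(1+o(1))M_\gamma h_*^{1+\gamma}-(1+o(1))\frac d{24}h_*^2
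=1+\big(C_\gamma+o(1)\big)\,d^{-\frac{1+\gamma}{1-\gamma}} .
\end{align*}
Since $R^{\rm C}_{\gamma,d}\le R^{\rm rad}_{\gamma,d}$, the theorem follows from Steps 3 and 4.
\end{proof}

It remains to justify \eqref{eq:Riemann}. The following lemma is a uniform version of the first term in Navot's extension \cite{Nav61} of the Euler--Maclaurin formula.

\begin{lemma}\label{lem:Riemann}
Let $0<\gamma<1$. Let $g\in C^2([0,\infty))$ satisfy $g(0)=1$ and $|g|+|g'|+|g''|\le Ke^{-s/2}$. Then, in the notation \eqref{eq:Sigma},
\[
\big|\Sigma_{h,\theta}[g]-I[g]-\zeta(-\gamma,\theta)h^{1+\gamma}\big|\le C(\gamma,K)\,h^2
\qquad\text{for all }h>0,\ \theta\in(0,1] .
\]
\end{lemma}

\begin{proof}
Let $b(t)=\{t-\theta\}-\frac12$, where the braces denote the fractional part, and let $F(s)=s^\gamma g(s)$. The function $b$ has slope $1$ and jumps by $-1$ at the points of $\theta+\mathbb Z$. As $F$ vanishes at $0$ and decays exponentially, integration by parts gives
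\[
\Sigma_{h,\theta}[g]-I[g]=h\int_0^\infty F'(s)\,b(s/h)\dd s .
\]
Write $F'=\gamma s^{\gamma-1}+G$ with $G=(s^\gamma(g-1))'$. The first part contributes
\[
h^{1+\gamma}\,\gamma\int_0^\infty t^{\gamma-1}b(t)\dd t=h^{1+\gamma}\,\zeta(-\gamma,\theta),
\]
by the standard representation of $\zeta$ as an improper integral \cite[\S25.11]{DLMF}.

The assumptions on $g$ imply that $G$ vanishes at $0$ and at infinity, and that $|G'(s)|\le C(\gamma,K)\min\{s^{\gamma-1},s^{\gamma-2}\}$. This bound is integrable. The primitive $b_1(t)=\int_0^tb$ satisfies $|b_1|\le1/8$. A second integration by parts yields
\[
\Big|h\int_0^\infty G(s)\,b(s/h)\dd s\Big|=h^2\Big|\int_0^\infty G'(s)\,b_1(s/h)\dd s\Big|\le\frac{h^2}8\int_0^\infty|G'(s)|\dd s .\qedhere
\]
\end{proof}

\appendix

\section{Proof of the inequality on the sphere}\label{app:sphere}

\begin{proof}[Proof of \eqref{eq:sphere}]
Put $D=k-1=2\beta$. Then $\nu_\ell^2-b_k=\ell(\ell+D-1)+D(2D-1)/12>0$. We may assume that the left side of \eqref{eq:sphere} is positive, so that $\xi>0$. Let $L$ be the largest index that contributes to the sum. We have
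\[
N_L\coloneqq\sum_{\ell=0}^Lm_\ell=\frac{(2L+D)(L+D-1)!}{D!\,L!},
\qquad
\sum_{\ell=0}^Lm_\ell\,\ell(\ell+D-1)=\frac D{D+2}\,L(L+D)\,N_L .
\]
Both formulas follow from \eqref{eq:mult} by induction on $L$. For the second one, the induction step is the identity $(L+D)(2L+D)-(L-1)(2L+D-2)=(D+2)(2L+D-1)$. Consequently, the left side of \eqref{eq:sphere} equals
\[
N_L\Big(\xi-\frac\beta{\beta+1}Y\Big),\qquad\text{where}\quad
Y\coloneqq t^2-\frac{(D-1)(D-2)}{12},\quad t\coloneqq L+\frac D2 .
\]

Next, $N_L=\frac{2t}{D!}\prod_{i=1}^{D-1}(t+i-\frac D2)$. We square this and pair $i$ with $D-i$. Since $\sum_{i=1}^{D-1}(i-\frac D2)^2=D(D-1)(D-2)/12$, the inequality between the arithmetic and geometric means gives
\[
\Big(\frac{D!\,N_L}2\Big)^2=t^2\prod_{i=1}^{D-1}\Big(t^2-\Big(i-\frac D2\Big)^2\Big)\le Y^D .
\]
Thus $N_L\le2Y^\beta/D!$. The function $Y\mapsto Y^\beta(\xi-\frac\beta{\beta+1}Y)$ on $(0,\infty)$ is maximal at $Y=\xi$. Therefore
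\[
N_L\Big(\xi-\frac\beta{\beta+1}Y\Big)\le\frac2{D!}\,\frac{\xi^{\beta+1}}{\beta+1}=\omega\,[\xi]^{\beta+1}.\qedhere
\]
\end{proof}

\section{Calculations for five variables}\label{app:five}

\begin{proof}[Proof of \eqref{eq:five}]
For $k=5$ and $c=1/60$ we have $a_\ell=\nu_\ell^2-b_5-\frac7{20}$. In particular, $a_0=2-\frac1{60}$ and $a_1=6-\frac1{60}$. Both sides of \eqref{eq:five} vanish for $\xi\le0$.

For $\xi\ge11/2$, inequality \eqref{eq:sphere} gives
\[
36\sum_\ell m_\ell(\xi-a_\ell)_+\le\Big(\xi+\frac7{20}\Big)^3
=\xi^3+\Big(\frac{21}{20}+\frac{147}{400\,\xi}+\frac{343}{8000\,\xi^2}\Big)\xi^2 .
\]
The last bracket is at most $1.05+0.067+0.002<9/8$.

For $0<\xi<11/2$ the left side of \eqref{eq:five} is $(\xi-a_0)_+$. Writing $\xi=3+s$ with $s>-3$, we find
\[
\xi^3+\frac98\xi^2-36(\xi-a_0)=\frac{21}{40}-\frac94s+\Big(\frac{81}8+s\Big)s^2\ge\frac{21}{40}-\frac94s+7s^2 .
\]
The last polynomial is positive, because its discriminant is $\frac{81}{16}-\frac{147}{10}<0$.
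\end{proof}

\end{document}
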